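\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{subsection}
\allowdisplaybreaks
\newcommand{\BC}{\mathbb C}
\newcommand{\BR}{\mathbb R}
\newcommand{\BQ}{\mathbb Q}
\newcommand{\BP}{\mathbb P}
\newcommand{\BA}{\mathbb A}
\newcommand{\BE}{\mathbb E}
\newcommand{\CK}{\mathcal K}
\newcommand{\CL}{\mathcal L}
\newcommand{\CF}{\mathcal F}
\newcommand{\CO}{\mathcal O}
\newcommand{\CalD}{\mathcal D}
\newcommand{\on}{\operatorname}
\newcommand{\vp}{\varphi}
\newcommand{\eps}{\varepsilon}
\newcommand{\db}{\bar\partial}

\begin{document}

\title[Hyperk\"ahler metrics of elliptic type]{Hyperk\"ahler metrics on affine symplectic varieties of elliptic type}
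\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a complete hyperk\"ahler metric on every affine symplectic orbifold of elliptic type. This class contains the Feigin--Odesskii moduli spaces that complete the reduced elliptic zastava of dominant degree. In dimension two it contains the surfaces of Tian and Yau.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

\subsection{Zastava and monopoles: general overview}
Let $G$ be a simply connected almost simple complex group. Its open zastava spaces on the affine line are moduli spaces of euclidean monopoles, and so they are hyperk\"ahler. Finkelberg, Matviichuk and Polishchuk~\cite{fmp} studied the zastava of an elliptic curve $E$. For simply laced $G$ they related the reduced elliptic zastava to an elliptic Coulomb branch, and identified it symplectically with an open part of a Feigin--Odesskii moduli space~\cite{fo}. They suggested that it is also a moduli space of monowalls~\cite{cw}. In physics such spaces appear as the vacua of five-dimensional gauge theories compactified on a torus~\cite{hv,ch}.

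Both interpretations predict a hyperk\"ahler metric. We show that a metric exists for a general reason, which can be read off from the poles of the symplectic form and involves no gauge theory.

\subsection{Varieties of elliptic type}
Let $M$ be an affine variety of dimension $2r$ with quotient singularities and with an algebraic symplectic form $\Omega$. We say that $(M,\Omega)$ is \emph{of elliptic type} if $M$ has logarithmic Kodaira dimension zero, $\Omega$ has logarithmic poles at infinity with holomorphic residues, and $r$ polar divisors of $\Omega^r$ meet (Definition~\ref{ell}). The model example of such a form is $\sum dw_k\wedge d\log y_k$ on $(E\times\BC^\times)^r$.

Our two main results are the following.

\medskip

A. \emph{Every $(M,\Omega)$ of elliptic type carries a complete hyperk\"ahler metric with holomorphic symplectic form $\Omega$. The K\"ahler form has a global potential growing like $(\log|z|)^{3/2}$ in an affine embedding, and the volume of a large ball of radius $R$ is comparable to $R^{4r/3}$} (Theorem~\ref{main}).

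\medskip

B. \emph{For simply laced $G$, a dominant degree and general parameters, the component of the Feigin--Odesskii moduli space containing the reduced elliptic zastava is affine and of elliptic type. Hence the reduced elliptic zastava has a hyperk\"ahler metric whose completion is this component} (Theorem~\ref{zastava}).

\medskip

For $G=\on{SL}(2)$ the space in B is the complement of the resultant hypersurface in $\BP^r\times\BP^r$. For $r=1$ this is a quadric surface minus an elliptic curve. For $r>1$ the hypersurface is singular. We do not prove that our metrics are unique, nor that they are isometric to the $L^2$-metrics of monowalls.

\subsection{Earlier work}
For the complement of a smooth anticanonical curve in a del Pezzo surface, A is due to Tian and Yau~\cite{ty}; these are the gravitational instantons of type $\mathrm{ALH}^*$, cf.~\cite{he}. Mochizuki~\cite{mo} proved a Kobayashi--Hitchin correspondence for monowalls, and asymptotic metrics on their moduli spaces are computed in~\cite{hkm,ch}.

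In higher dimension, complete Ricci-flat K\"ahler metrics on complements of reducible anticanonical divisors in Fano manifolds are studied in~\cite{cl,cty,ample}. Ricci-flatness alone is not enough for A. On a compact Calabi--Yau manifold every holomorphic form is parallel, but Collins and Guenancia~\cite{cg} showed that the Bochner principle can fail for complete Calabi--Yau metrics on affine varieties.

We use several known devices. The integrability estimate in \S\ref{subsol} is modelled on~\cite{yl}. Mean value inequalities were derived from auxiliary Monge--Amp\`ere equations in~\cite{gps}. Twisted equations that produce a lower Ricci bound appear in~\cite{dps}.

\subsection{Outline of the proof}
We do not construct a model metric at infinity. In \S\ref{sec2} we compactify $M$ and show that no nonzero regular function vanishes along a polar divisor of $\Omega^r$. After some preparation in \S\ref{sec3}, we prove in \S\ref{sec4} that a bound on $|\Omega|$ propagates control of a K\"ahler potential from one large scale to all smaller scales. In \S\ref{sec5} this gives a nonempty compact family of complete Ricci-flat metrics with $|\Omega|$ bounded. In \S\ref{sec6} we minimize $\sup|\Omega|$ over this family. If a minimizer were not hyperk\"ahler, we could rescale the eigenspaces of $\Omega$ far out and decrease the supremum. Zastava are treated in \S\ref{sec7}.

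\section{Varieties of elliptic type}\label{sec2}

\subsection{Definition}
Throughout, $M$ is an irreducible affine variety of dimension $n=2r>0$ with quotient singularities, and $\Omega$ is an algebraic symplectic form on its smooth locus. Let $X_0$ be a smooth projective variety with a simple normal crossing (snc) divisor $D_0$ such that $X_0\smallsetminus D_0$ is a resolution of $M$.

\begin{defn}\label{ell}
The pair $(M,\Omega)$ is \emph{of elliptic type} if

(a) near any point of $D_0=\{z_1\cdots z_k=0\}$ we have $\Omega=\sum_i d\log z_i\wedge a_i+a_0$ with holomorphic forms $a_i$;

(b) $\Omega^r$ has poles along $r$ components of $D_0$ that have a common point;

(c) if $f\in\BC[M]$ and $f\cdot(\Omega^r)^{\otimes m}$ is a section of $m(K_{X_0}+D_0)$ for some $m\geq1$, then $f$ is constant.
\end{defn}

Condition (a) means that along every divisorial valuation $\Omega$ has at most a logarithmic pole, with a residue that is holomorphic on a smooth projective model of the divisor. None of the conditions depends on $X_0$. By (a), the poles of $\Omega^r$ are simple, and at most $r$ of them meet. We call a divisorial valuation \emph{essential} if $\Omega^r$ has a pole along it.

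Until \S\ref{sec7} we assume that $(M,\Omega)$ is of elliptic type.

\subsection{A minimal compactification}
We refer to~\cite{ko} for dlt pairs. A \emph{stratum} of a dlt pair $(X,D)$ is an irreducible component of an intersection of components of $D$. The strata are the log canonical centers; they are normal and have rational singularities.

\begin{prop}\label{model}
There is a $\BQ$-factorial projective variety $X\supset M$ such that $D=X\smallsetminus M$ is a divisor with the following properties.

\textup{(a)} The pair $(X,D)$ is dlt, and $\on{div}\Omega^r=-D$.

\textup{(b)} There is a base point free divisor $H\geq0$ with support $D$ such that $|H|$ is an embedding near the generic point of each stratum. Moreover, $H\sim H'+H''$, where $H'$ is ample and $H''\geq0$ contains no stratum.

\textup{(c)} Every stratum $W$ has $H^1(W,\CO_W)\neq0$.

\textup{(d)} Strata of codimension $r$ exist. They are abelian varieties contained in the snc locus of $(X,D)$.
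\end{prop}

\begin{proof}
We obtain $X_0$ by blowing up a projective closure of $M$. Let $F$ be the sum of the exceptional divisors not contained in $D_0$; we may assume that $D_0+F$ is snc. There is an ample divisor $H_0$ supported on $D_0+F$ with positive coefficients along $D_0$. Since quotient singularities are rational, $\Omega^r$ is regular off $D_0$. So
\[K_{X_0}+D_0+\tfrac12F\sim_\BQ N:=\on{div}\Omega^r+D_0+\tfrac12F\geq0,\]
and $N$ has Iitaka dimension zero by Definition~\ref{ell}(c). Subtracting a small multiple of $H_0$ and adding a general equivalent divisor, we see that $D_0+\frac12F$ is $\BQ$-linearly equivalent to a big klt boundary. By~\cite[Corollaries 1.4.2, 3.9.2]{bchm}, the $N$-minimal model program with scaling of $H_0$ ends with a $\BQ$-factorial model $X$ on which $N$ is semiample, hence zero. Thus the contracted divisors are exactly the components of $N$. The image $D$ of $D_0$ satisfies (a).

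The image of $H_0$ is nef by the definition of scaling, and it is big. It is semiample by the base point free theorem. Let $H$ be a large multiple of it. The map $X_0\dasharrow X$ is an isomorphism at the generic points of the strata, since discrepancies increase strictly over the loci modified by the program. So (b) follows from the ampleness of $H_0$. The varieties $X\smallsetminus D$ and $M$ are isomorphic in codimension one, and $|H|$ gives a small projective birational morphism $X\smallsetminus D\to M$. It is an isomorphism, as $M$ is $\BQ$-factorial.

By (a), $\Omega$ is a nondegenerate logarithmic form on the snc locus. Let $W$ be a component of $D_1\cap\dots\cap D_k$, with $D_i=\{z_i=0\}$ at its general point. By Definition~\ref{ell}(a), the vectors $\xi_i=z_i\partial_{z_i}$ span an isotropic subspace along $W$. Hence the residues $\eta_i=\iota_{\xi_i}\Omega|_W$ are linearly independent $1$-forms on $W$. They are holomorphic on a resolution, which proves (c).

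By Definition~\ref{ell}(b) there is a stratum $W$ with $k=r$. If $f_i$ is a local equation of a Cartier multiple $mD_i$, the Hamiltonian vector field $v_i$ of $\frac1m\log f_i$ is regular in codimension one. So it is regular, and it preserves the components of $D$. Up to sign, the restrictions $v_i|_W$ form the frame dual to $(\eta_i)$. In particular they are global vector fields on $W$. They lift to a functorial resolution $\widetilde W$ and trivialize its tangent bundle. Hence $\widetilde W$ is an abelian variety, and so $\widetilde W=W$. The local flows of the $v_i$ preserve the snc locus and are transitive on $W$. This proves (d).
\end{proof}

\subsection{Positivity}
The next lemma will keep the minima of our potentials from escaping to infinity.

\begin{lem}\label{positive}
If $0\neq f\in\BC[M]$ and $v$ is an essential valuation, then $v(f)\leq0$.
\end{lem}

\begin{proof}
Suppose not. Let $\lambda>0$ be the maximum of $v(f)/v(H)$ over the essential divisors of a log resolution of $(X,D+\on{div}f+H'')$. For $0<\delta\ll\eps\ll1$ set
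\[D'=D+\eps(\on{div}f-\lambda H)+\delta H''.\]
Then $D'$ is effective, $(X,D')$ is log canonical, and $-(K_X+D')$ is ample. A divisor attaining the maximum has discrepancy $-1$, so its center $W$ is both a log canonical center of $(X,D')$ and a stratum. The Ambro--Fujino vanishing theorem~\cite[Theorem 11.1]{fu} says that in this situation $\CO_X$ and the ideal sheaf of $W$ have no higher cohomology. Thus $H^1(W,\CO_W)=0$, contrary to Proposition~\ref{model}(c).
\end{proof}

\section{Potentials}\label{sec3}

\subsection{Notation}\label{notation}
We view $M$ as an orbifold; ``smooth'' means smooth in orbifold charts. We write $dd^c=i\partial\db$, and abbreviate plurisubharmonic to psh. For a basis $1,f_1,f_2,\ldots$ of $H^0(X,\CO(H))$ we set
\[\rho=1+\log\big(1+\textstyle\sum|f_k|^2\big),\qquad \omega_0=dd^c\rho,\qquad M_s=\{\rho<s\}.\]
We fix a finite morphism $p\colon M\to\BC^n$. Then $1+\log(1+|p|^2)\asymp\rho$. Here $f\lesssim g$ means $f\leq Cg$, and $\asymp$ means both inequalities. \emph{The large parameters $s$ and $t$ are always related by $t=s^{3/2}$.}

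Given a K\"ahler form $\omega$, at each point there is a coframe in which
\[\omega=i\sum_{k=1}^n e_k\wedge\bar e_k,\qquad \Omega=\sum_{k=1}^r\sqrt{\lambda_k}\,e_{2k-1}\wedge e_{2k}.\]
The volume form $\mu=\lambda_1\cdots\lambda_r\,\omega^n$ is a constant multiple of $\Omega^r\wedge\bar\Omega^r$. We set $q=q(\omega)=|\Omega|^2=\sum\lambda_k$. If $\omega^n=\mu$, then $\omega$ is Ricci-flat, $q\geq r$, and $\Delta q=|\nabla\Omega|^2$, where $\Delta=\on{tr}_\omega dd^c$. If moreover $q\equiv r$, then all $\lambda_k=1$ and $\Omega$ is parallel, so $(\omega/2,\on{Re}\Omega,\on{Im}\Omega)$ is a hyperk\"ahler triple.

A \emph{potential} is a smooth strictly psh function $\vp$. We then write $\omega=dd^c\vp$ and $P=|\partial\vp|^2_\omega$. Note that $\Delta\vp=n$.

Let $X_1\to X$ be a log resolution that is an isomorphism over the snc locus. In local coordinates on $X_1$ the density of $\mu$ is comparable to $\prod|z_i|^{2b_i}$, where $b_i=-1$ for the components of $D$ and $b_i\geq0$ otherwise. Hence $\mu(M_s)\asymp s^r$.

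Let $f,g\geq0$ be smooth psh functions with $\{f\leq b\}$ compact, and let $\Xi$ be a closed positive $(n-1,n-1)$-form. Integrating $(b-f)_+^2\,dd^cg\wedge\Xi$ by parts gives the Chern--Levine--Nirenberg inequality: for $0<a<b$,
\begin{equation}\label{cln}
\int_{f\leq a}dd^cg\wedge\Xi\leq\frac{2b}{(b-a)^2}\,\sup_{f\leq b}g\int_{f\leq b}dd^cf\wedge\Xi .
\end{equation}

\subsection{Known results}
We use the following four theorems.

\smallskip

(K) Let $\theta$ be a closed semipositive $(1,1)$-form of volume $V>0$ on a compact K\"ahler $n$-fold. Let $\nu$ and $F\nu$ be probability measures with $\|F\|_{L^2(\nu)}\leq C$ and $\int e^{-c(v-\sup v)}d\nu\leq C$ for all $\theta$-psh $v$. Then $(\theta+dd^cv)^n=VF\nu$ has a solution whose oscillation is bounded in terms of $n,c,C$. This is Ko\l odziej's estimate in the form~\cite[Theorem A]{dgg}.

(D) On a compact domain with smooth boundary, the Dirichlet problem for $(dd^c\vp)^n=F(x,\vp)\mu$ with smooth data and $F>0$ has a smooth strictly psh solution, provided it has a smooth strictly psh subsolution~\cite[Theorem 1.1]{gl}.

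(CY) Let $U$ be a regular sublevel set of a strictly psh exhaustion, and let $F$ be smooth on $\bar U$. Then $(dd^c\vp)^n=e^{\vp/t+F}\mu$ has a solution on $U$ with $\vp\to\infty$ at $\partial U$ and $P$ bounded~\cite[Theorem 4.4]{cy2}.

(L) On a complete manifold with $\on{Ric}\geq0$, the averages of a bounded subharmonic function over large concentric balls tend to its supremum~\cite[Theorem 4]{li}.

\smallskip

We apply (K) on the manifold $X_1$. The proofs of the other three, and of the gradient estimate for harmonic functions~\cite{cy1}, use local estimates, the maximum principle and comparison geometry. They hold on orbifolds without change.

\subsection{Subsolutions}\label{subsol}
Let $\nu_s$ be the probability measure proportional to $e^{-\rho/s}\mu$. The normalizing factor is $\asymp s^{-r}$.

\begin{lem}\label{sub}
\textup{(a)} There are $c,C>0$ independent of $s$ such that $\int e^{-c(v-\sup v)/s}d\nu_s\leq C$ for every $\omega_0$-psh function $v$ on $X_1$.

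\textup{(b)} For every open $U\subset M_s$ there is a locally bounded psh function $\psi$ on $M$ with $(dd^c\psi)^n\geq\mu$ on $U$ and $0\leq\psi\lesssim t\,(\mu(U)/s^r)^{1/2n}$ on $M_s$.
\end{lem}

\begin{proof}
(a) Let $\sup v=0$. By the uniform Skoda estimate, $e^{-av}$ has bounded Lebesgue integral for some fixed $a>0$. Cut a chart of $X_1$ into the boxes $\{\tau_i\leq-\log|z_i|\leq\tau_i+1\}$, $\tau\in\mathbb N^n$. The mean of $e^{-av}$ over a box is $\lesssim e^{2\sum\tau_i}$. By Jensen's inequality the mean of $e^{-\delta av/s}$ is $\lesssim e^{2\delta\sum\tau_i/s}$ for $0<\delta<1$. The $e^{-\rho/s}\mu$-measure of the box is
\[\lesssim\exp\Big(-\frac{c'}{s}\sum_{b_i=-1}\tau_i-2\sum_{b_i\geq0}\tau_i\Big).\]
For small $\delta$ the sum of the products over all boxes is $\lesssim s^r$.

(b) Apply (K) to $\theta=\omega_0/s$, $\nu=\nu_s$, and $F$ proportional to $1+\nu_s(U)^{-1/2}1_U$. We get $v$ with $0\leq v\lesssim s$ and $(\omega_0+dd^cv)^n\gtrsim\nu_s(U)^{-1/2}s^{-r}\mu$ on $U$. Take $\psi=C\sqrt s\,\nu_s(U)^{1/2n}(\rho+v)$.
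\end{proof}

In the next corollary the implied constants depend on $C$.

\begin{cor}\label{mv}
Let $\vp$ be a potential with $\omega^n\leq C\mu$.

\textup{(a)} Let $U\subset M_s$ be open and relatively compact in the domain of $\vp$. If $\ell$ is smooth and psh, and $\ell\leq\vp$ on $\partial U$, then $\sup_U(\ell-\vp)\lesssim t\,(\mu(U)/s^r)^{1/2n}$.

\textup{(b)} Suppose that $\{\vp\leq2t\}$ is a compact subset of $M_{Cs}$, on which $P\leq Ct$. If $f\geq0$ is continuous and $\Delta f\geq-Cf/t$, then
\[\sup_{\vp\leq t}f\lesssim s^{-r}\int_{\vp\leq2t}f\mu.\]
\end{cor}

\begin{proof}
(a) Compare $\vp$ with $\ell+C^{1/n}(\psi-\sup_{M_s}\psi)$.

(b) Let $t\leq t'<t''\leq2t$, $\delta=(t''-t')/t$, $a=\sup_{\vp\leq t''}f$, and $k>0$. Consider
\[w=f-k-a(\vp-t')_+^2/(\delta t)^2,\qquad U=\{w>0,\ \vp<t''\}.\]
Then $w=0$ on $\partial U$, $-\Delta w\lesssim a/(\delta^2t)$ on $U$, and $\mu(U)\leq k^{-1}\int f\mu$. The function $\psi$ of Lemma~\ref{sub}(b) has $\Delta\psi\gtrsim1$ on $U$, by the inequality of arithmetic and geometric means. So the maximum principle gives $w\lesssim a\delta^{-2}(\mu(U)/s^r)^{1/2n}$. For $k=C'\delta^{-4n}s^{-r}\int f\mu$ we obtain
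\[\sup_{\vp\leq t'}f\leq\tfrac12\sup_{\vp\leq t''}f+k.\]
It remains to iterate, with the values of $\delta$ forming a geometric progression of sum $1$ and ratio close to $1$.
\end{proof}

\subsection{The gradient of a potential}

\begin{lem}\label{grad}
\textup{(a)} Let $\vp\geq0$ be a potential on a domain $U$ with $\on{Ric}\omega\geq-k\omega$, $k\geq0$. Then for every $a>0$,
\[\frac P{(a+\vp)^2}\leq\max\Big(\frac{n+2}a+\frac k2,\ \limsup_{\partial U}\frac P{(a+\vp)^2}\Big).\]
Here the limit is taken outside larger and larger compact subsets of $U$.

\textup{(b)} Suppose that potentials $\vp,\vp'$ are constant on a smooth real hypersurface, along which $d\vp'=\lambda\,d\vp\neq0$. Then $P'\omega'^n=\lambda^{n+1}P\omega^n$ along it.
\end{lem}

\begin{proof}
(a) In a unitary frame put $S_{ij}=\nabla_i\nabla_j\vp$ and $V^i=\vp_{\bar i}$. Then
\begin{equation}\label{bochner}
\partial P=\partial\vp+S(V,\cdot),\qquad\Delta P=|S|^2+n+\on{Ric}(V,\bar V).
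\end{equation}
At an interior maximum of $\log P+\eta(\vp)$ we have $\partial P=-P\eta'\partial\vp$, and so $|S|\geq|1+P\eta'|$. Taking the Laplacian there gives
\[0\geq(n+1)/P+(n+2)\eta'+\eta''P-k.\]
Now take $\eta=-2\log(a+\vp)$.

(b) We have $P\omega^n=ni\,\partial\vp\wedge\db\vp\wedge\omega^{n-1}$, and $\omega'=\lambda\omega$ on the complex tangent spaces of the hypersurface.
\end{proof}

We usually apply (a) at a point $x$ with $a=\vp(x)$. When the boundary term vanishes, this gives
\begin{equation}\label{grad2}
P\leq4(n+2)\vp+2k\vp^2.
\end{equation}

\section{An a priori estimate}\label{sec4}

\subsection{Statement}
We consider potentials that satisfy, on a sublevel set,
\begin{equation}\label{bounds}
C_0^{-1}\mu\leq\omega^n\leq C_0\mu,\qquad q\leq C_0,\qquad P\leq C_0\vp.
\end{equation}
Then both $\Omega$ and the Poisson bivector $\Omega^{-1}$ have bounded norm. Set $L=2^{15}$, so that $L^{2/3}=2^{10}$.

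\begin{prop}\label{key}
Let $\vp$ be a potential on $M_{2^{11}Ks}$ with $\inf\vp=0$ and $\vp\leq C_1t$. Suppose that $\{\vp\leq Lt\}\subset M_{2^{10}Ks}$, and that \eqref{bounds} holds on $\{\vp\leq Lt\}$. If $K\geq K_0(C_0)$ and $t\geq t_0(C_0,C_1,K)$, then
\[M_{cs}\subset\{\vp\leq t\}\subset M_{Ks/2},\]
where $c>0$ depends only on $C_0$ and $K$.
\end{prop}

The proof occupies the rest of this section. We fix $C_0,C_1$ and $K\geq1$, and take a sequence of such potentials with $t\to\infty$. It suffices to prove the conclusion along a subsequence. \emph{In this section the constants in $\lesssim$ do not depend on $K$ or $C_1$}; the symbols $O,o$ may depend on them.

\subsection{The tropical limit}
Let $Y$ be a stratum of codimension $r$. Cover it by finitely many unit polydiscs with coordinates $(z,x)\in\BC^r\times\BC^r$, in which $D=\{z_1\cdots z_r=0\}$, so that the parts $\{|x_k|<1/2\}$ still cover $Y$. On overlaps each $z_i$ changes by a unit. We have $\rho=-\sum a_i\log|z_i|+O(1)$ with $a_i>0$.

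For $\tau\in\BR^r$ with large entries, let $m(\tau)$ be the maximum of $\vp$ on the sets $\{|z_i|=e^{-\tau_i},\ |x_k|\leq1/2\}$ of all the charts. It is convex in $\tau$. Along a subsequence, $m(sy)/t$ converges locally uniformly to a convex function $u=u_Y\geq0$ on the open simplex
\[\Sigma_Y=\big\{y\in\BR^r_{>0}:\ \textstyle\sum a_iy_i<2^{11}K\big\}.\]

Let $Q(\tau)$ be the union over the charts of the boxes $\{|\tau_i+\log|z_i||<C,\ |x_k|<3/4\}$, with $C$ large and fixed. We measure forms on it in the flat coordinates $(\log z,x)$. If $\Lambda$ exceeds the Lipschitz constant of $u$ near $y$, then for large $t$
\begin{equation}\label{box}
\int_{Q(sy)}\big(|\vp-m(sy)|+|d\vp|+|dd^c\vp|\big)\mu\lesssim\Lambda\sqrt s.
\end{equation}
Indeed, $m$ is $\Lambda\sqrt s$-Lipschitz near $sy$. So on a larger union of boxes the psh function $(\vp-m(sy))/(\Lambda\sqrt s)$ is bounded above, and it vanishes at an interior point. Since $Y$ is compact and connected, these unions are connected and have uniformly bounded geometry. Thus \eqref{box} is the usual $L^1$-estimate for subharmonic functions.

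In particular $\vp/t$ converges to $u$ in measure, and the supremum of $\vp/t$ on $Q(sy)$ tends to $u(y)$. The part of $M_{2^{10}Ks}$ outside the regions $\{|z_i|<e^{-\delta s}\text{ for all }i\}$ of the strata $Y$ has measure $O(\delta s^r)$. Hence, putting
\[I_k(a)=\sum_Y\int_{u_Y<a}|y|^k\,dy,\]
we have for $a<a'\leq L$
\begin{equation}\label{moment}
\limsup\ s^{-r-k}\int_{\vp<at}\rho^k\mu\lesssim I_k(a'),\qquad I_1(L)\lesssim K^{r+1}.
\end{equation}

\subsection{Monotonicity}
Let $h(\tau)=\max\{\vp:\log|p|\leq\tau\}$. This function is convex and increasing, and $0\leq h\leq C_1t$. So it is $O(\sqrt s)$-Lipschitz on an interval $[0,c_1s]$, where $c_1>0$ depends only on $M$.

\begin{lem}\label{monotone}
Each $u_Y$ is nondecreasing along the rays from the origin, and $h(0)=o(t)$.
\end{lem}

\begin{proof}
We may assume that $h(0)/t\to u_0$. The Lipschitz bound gives $u(y)\leq u_0+O(|y|)$. We claim that $u\geq u_0$.

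The psh functions $(\vp-h(0))/\sqrt s$ are bounded above by $O(\rho)$, and their maximum on $\{|p|\leq1\}$ is zero. So a subsequence converges in $L^1_{\rm loc}(M)$ to a psh function $\psi\leq O(\rho)$. Suppose that $u<u_0-\delta$ on a ball $\mathcal B\subset\Sigma_Y$. The convex function $(m-h(0))/\sqrt s$ is bounded above at a fixed point $\tau^0$, and is at most $-\delta s/2$ on $s\mathcal B$. By convexity, in the limit $\psi\leq O(1)-\delta\lambda/2$ over the points $\tau^0+\lambda y$, for $y\in\mathcal B$ and $\lambda>0$.

By the H\"ormander--Bombieri theorem, applied on an affine open subset where $p$ is \'etale, for each $N$ there is a holomorphic $f\neq0$ with
\[\int|f|^2e^{-N\psi-C\rho}\mu<\infty,\]
where $C$ does not depend on $N$. Such an $f$ extends to $M$ and has polynomial growth, so it is regular. For large $N$ the mean value inequality on the boxes shows that $f$ decays exponentially in the directions $y\in\mathcal B$. A rational $y$ then defines an essential monomial valuation that is positive on $f$. This contradicts Lemma~\ref{positive} and proves the claim.

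Monotonicity follows by convexity. Finally, Corollary~\ref{mv}(a) with $\ell=\delta t$ shows that $s^{-r}\mu\{\vp<\delta t\}$ stays away from zero for each $\delta>0$. By \eqref{moment}, $\min_Y\inf u_Y=0$, and so $u_0=0$.
\end{proof}

\subsection{Two inequalities}
The first inequality comes from the bound on $\Omega$, and the second from the bound on $\Omega^{-1}$.

\begin{lem}\label{two}
For $k\geq0$ and $1\leq a<a'\leq L$ we have, with constants depending also on $k,a,a'$,
\[I_{k+4}(a)\lesssim\sum_Y\int_{u_Y<a}|y|^k|\nabla u_Y|^2dy\lesssim I_{k+1}(a').\]
\end{lem}

\begin{proof}
By Proposition~\ref{model}(b), one of the charts contains a small closed $x$-ball on which $\omega_0|_Y$ is positive. Let $\bar m(\tau)$ be the mean of $\vp$ over the product of this ball and the torus $\{|z_i|=e^{-\tau_i}\}$. It is convex, and $\bar m(sy)/t\to u$ by \eqref{box}. Hence $(\nabla\bar m)(sy)/\sqrt s\to\nabla u$ almost everywhere.

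For a unit vector $e\in\BR^r$ put $\xi=\sum e_iz_i\partial_{z_i}$. Up to a constant factor, $\partial_e^2\bar m$ is the mean of $|\xi|^2_\omega$. The form $\Omega$ is uniformly nondegenerate in the coordinates $(\log z,x)$, and $q\leq C_0$ over $\{u<L\}$. So $1\lesssim|\xi|_\omega^2\,|dd^c\vp|$ there. By the Cauchy--Schwarz inequality and \eqref{box}, the means of $\partial_e^2\bar m$ over unit cubes are $\gtrsim1/(\Lambda\sqrt s)$. In the limit we get
\[\partial_e^2u\gtrsim1/|\nabla u|\quad\text{almost everywhere on }\{u<L\}.\]
By Lemma~\ref{monotone}, the set $\{u<a\}$ meets the ray $\BR_{>0}e$ in an interval $(0,l)$. By convexity the radial derivative of $u$ lies between $0$ and $2L/l$ on $(0,l/2)$. So the mean of $1/|\nabla u|$ over $(l/4,l/2)$ is $\lesssim l^{-2}$, and the mean of $|\nabla u|^2$ is $\gtrsim l^4$. Integration in polar coordinates gives the first inequality.

Let $\Theta=(\Omega\wedge\bar\Omega)^{r-1}$ and $Z=\Omega^{-1}(\partial\vp)$. For a semipositive $(1,1)$-form $\theta$, the form $\theta\wedge i\partial\vp\wedge\db\vp\wedge\Theta$ is a constant multiple of $|Z|^2_\theta\,\mu$. Choose $a<a''<a'$ and put $\chi=(a''t-\vp)_+^3/t^2$, a convex decreasing function of $\vp$. By Stokes' theorem,
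\begin{align*}
\int_{\vp<at}\rho^k|Z|^2_{\omega_0}\mu
&\lesssim-\int\chi'\,dd^c\rho^{k+1}\wedge i\partial\vp\wedge\db\vp\wedge\Theta
=\int\rho^{k+1}dd^c\chi\wedge\omega\wedge\Theta\\
&\lesssim\int\rho^{k+1}\chi''|Z|_\omega^2\,\mu\lesssim\int_{\vp<a''t}\rho^{k+1}\mu .
\end{align*}
The last step uses $|Z|^2_\omega\lesssim P\lesssim t$.

Along $Y$ the vectors $z_i\partial_{z_i}$ span a Lagrangian subspace. So the brackets $\{x_k,x_l\}$ vanish on $Y$, and the matrix $\{\log z_i,x_k\}$ is invertible. Therefore, over our $x$-ball,
\[\sum_i|z_i\partial_{z_i}\vp|\lesssim|Z|_{\omega_0}+|z|\,|d\vp|.\]
By \eqref{box} the last term is exponentially small in the mean over compact subsets of $\Sigma_Y$. The mean of the left side dominates $|\nabla\bar m|$. We divide the previous display by $s^{r+k+1}$ and apply Jensen's inequality, Fatou's lemma and \eqref{moment}. This gives the second inequality.
\end{proof}

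\subsection{Proof of Proposition~\ref{key}}
Suppose that $\vp(x)\leq t$ and $\rho(x)\geq Ks/2$ at some point $x$. Put
\[\ell=8t\Big(\frac\rho{Ks}-\frac14\Big),\qquad U=\{\vp<\ell\}.\]
Then $(\ell-\vp)(x)\geq t$, and $U\subset\{\vp<Lt/2,\ \rho>Ks/4\}$. Applying Lemma~\ref{two} $n+1$ times, we get $I_{3n+4}(2L/3)\lesssim I_1(L)\lesssim K^{r+1}$. By \eqref{moment}, $\mu(U)\lesssim(Ks)^rK^{-3n-3}$. Corollary~\ref{mv}(a) now gives
\[t\lesssim(Ks)^{3/2}K^{-(3n+3)/2n}=tK^{-3/2n}.\]
This is false for $K\geq K_0(C_0)$, which proves the second inclusion.

For the first inclusion we may assume that $h(c_1s)>t$. Since $h(0)=o(t)$, there is $\tau\in(1,c_1s)$ with $h(\tau)=t$, and then $h(\tau-1)=t-o(t)$. Put $\rho_1=\log(1+|p|^2)$. Applying \eqref{cln} $n-1$ times, we find
\[\int_{\vp\leq t}\omega\wedge(dd^c\rho_1)^{n-1}\lesssim(Ks/t)^{n-1}(Ks)^r=K^{n+r-1}\sqrt s.\]
The sum $p_*\vp$ of $\vp$ over the fibers of $p$ is a nonnegative psh function on a ball in $\BC^n$. Let $\mathfrak m$ be its mean on the sphere of radius $e^\tau$. The Poisson and Jensen formulas give
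\[h(\tau-1)\lesssim\mathfrak m\lesssim h(0)+\tau K^{n+r-1}\sqrt s.\]
Hence $\tau\gtrsim K^{1-n-r}s$. The proposition is proved. \hfill$\Box$

\section{Ricci-flat metrics}\label{sec5}

\subsection{Compactness}

\begin{defn}
(1) A \emph{solution} is a potential $\vp$ on $M$ such that $\omega^n=\mu$, $\min\vp=0$, $1+\vp\asymp\rho^{3/2}$, $P\lesssim\vp$, and $q$ is bounded.

(2) A \emph{$(C,t)$-potential} is a potential $\vp$ on $M_{2Cs}$ such that $\inf\vp=0$, $\vp\leq Ct$, $\{\vp\leq t\}\subset M_{Cs}$, and \eqref{bounds} holds on $\{\vp\leq t\}$ with $C_0=C$.
\end{defn}

The metric of a solution is complete, because $\sqrt\vp$ is proper and Lipschitz.

\begin{prop}\label{compact}
\textup{(a)} Let $\vp_j$ be $(C,t_j)$-potentials with $t_j\to\infty$. Suppose that $\omega_j^n=e^{a_j\vp_j-b_j\rho+c_j}\mu$, where $a_j,b_j\geq0$ tend to $0$ and $c_j\to c$. Then a subsequence converges smoothly on compact sets to $e^{c/n}$ times a solution.

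\textup{(b)} For each $\Lambda$, the set of solutions with $q\leq\Lambda$ is compact.
\end{prop}

\begin{proof}
(a) Put $K=\max(C,K_0)$ and $t_j'=(C/K)^{3/2}t_j$. We apply Proposition~\ref{key} successively at $t=t'_j/L,\ t'_j/L^2,\ldots$ We must check that $\vp_j\leq C_1t$ on $M_{2^{11}Ks}$ with a fixed $C_1$. Let $c$ now denote the constant of that proposition, and choose $m$ with $2^{10m}c\geq2^{11}K$. During the first $m$ steps the required bound follows from $\vp_j\leq Ct_j$. Afterwards it follows from the first inclusion at $L^mt$. So the induction continues down to a fixed $t_0$, and $1+\vp_j\asymp\rho^{3/2}$ uniformly in $j$.

Since $P_j\lesssim\vp_j$, the unit $\omega_j$-balls centered in a compact set stay in a fixed compact set. Also $\on{Ric}\omega_j\geq-a_j\omega_j$. By the gradient estimate~\cite{cy1}, each regular function is locally Lipschitz, uniformly in $j$. Hence balls of a small fixed radius lie in orbifold charts, and the same estimate applies to the coordinates of the charts. Thus the $\omega_j$ are locally bounded below, and by the equation also above. The Evans--Krylov and Schauder estimates finish the proof.

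(b) By \eqref{grad2}, such a solution satisfies \eqref{bounds} with $C_0$ depending only on $\Lambda$. For some $K=2^mK_0$ it has $\{\vp\leq t\}\subset M_{Ks}$ for all large $t$. Applying Proposition~\ref{key} $m+1$ times, we get $M_{cs}\subset\{\vp\leq t\}\subset M_{K_0s}$ for all large $t$, where $c$ depends only on $\Lambda$. So $\vp$ is a $(C,t)$-potential for all large $t$, with $C=C(\Lambda)$, and (a) applies.
\end{proof}

\subsection{Existence}

\begin{prop}\label{exist}
A solution exists.
\end{prop}

\begin{proof}
Fix a large $t$. Exhaust $M$ by regular sublevel sets $U$ of a smooth strictly psh function. By (CY) we solve
\[(dd^c\vp_U)^n=e^{\vp_U/t-\rho/s}\mu\]
on $U$, with infinite boundary values. These metrics have $\on{Ric}\omega\geq-\omega/t$.

By (K) and Lemma~\ref{sub}(a), there is $v$ with $-Cs\leq v\leq0$ such that $(\omega_0+dd^cv)^n$ is proportional to $\nu_{2s}$. Then $\frac12\sqrt s(\rho+v)-C't$ is a subsolution of our equation. So, with a constant independent of $t$ and $U$,
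\begin{equation}\label{lower}
\vp_U\geq\tfrac12\sqrt s\,\rho-Ct.
\end{equation}

As $U$ grows, $\vp_U$ decreases to a locally bounded solution $\sqrt s(\rho+w)$ of the same equation on $M$. Near a general point of $D=\{z_1=0\}$, the function $\rho$ is pluriharmonic up to a bounded term, and $\mu$ is comparable to the Lebesgue measure in the coordinates $(\log z_1,z_2,\ldots,z_n)$. Comparison with the K\"ahler--Einstein potential of a ball of fixed radius in these coordinates shows that $w$ is bounded above there. As $X$ is normal, $w$ extends to an $\omega_0$-psh function on $X$. Therefore
\[s^re^{\sup w/s}\lesssim\int e^{w/s}\mu=s^r\int_M(\omega_0+dd^cw)^n\lesssim s^r,\]
where the first step uses Lemma~\ref{sub}(a) and Jensen's inequality. Thus $\sup w\lesssim s$. By Hartogs' lemma, on any given compact set
\begin{equation}\label{upper}
\vp_U\leq\sqrt s\,\rho+Ct\quad\text{for large }U.
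\end{equation}

Let $\vp=\vp_U-\min\vp_U$ for a large $U$. By \eqref{lower}, \eqref{upper} and \eqref{grad2}, it satisfies all the conditions on a $(C,2t)$-potential, except perhaps the bound on $q$. The form $q\,\omega^n$ is a constant multiple of $\Omega\wedge\bar\Omega\wedge\omega^{n-2}$. We apply \eqref{cln} $n-2$ times with $f=\rho$ and $g=\vp$:
\[\int_{\vp\leq2t}q\mu\lesssim(t/s)^{n-2}\int_{M_{C's}}\Omega\wedge\bar\Omega\wedge\omega_0^{n-2}\lesssim s^{r-1}\cdot s.\]
The last step uses Definition~\ref{ell}(a), by which the density of the integrand on $X_1$ is $\lesssim\sum|z_i|^{-2}$, the sum being over the boundary components. Bochner's formula gives $\Delta q\geq-2q/t$. So $q\lesssim1$ on $\{\vp\leq t\}$ by Corollary~\ref{mv}(b). Now let $t\to\infty$ and apply Proposition~\ref{compact}(a).
\end{proof}

\subsection{Volume growth}

\begin{lem}\label{balls}
Let $\vp$ be a solution, and let $d$ be the distance from a fixed point. Then $1+\vp\asymp1+d^2$, and $\mu\{d<R\}\asymp R^{4r/3}$ for large $R$.
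\end{lem}

\begin{proof}
The bound on $P$ gives $\vp\lesssim1+d^2$. Let $\vp(x)\leq t$, and let $U$ be the ball of radius $\sqrt t$ about $x$. Then $U\subset M_{Cs}$. The squared distance from $x$ has bounded Laplacian from above, while the function $\psi$ of Lemma~\ref{sub}(b) has $\Delta\psi\geq n$ on $U$. The maximum principle gives $t\lesssim\sup_U\psi$, that is, $\mu(U)\gtrsim s^r$.

Hence $\{\vp\leq t\}$ is covered by a bounded number of balls of radius $2\sqrt t$. The sets $\{|p|<R\}$ are connected for large $R$, so $\{\vp\leq t\}$ lies in a connected subset of $\{\vp\leq Ct\}$. Thus its diameter is $\lesssim\sqrt t$. Finally, $\mu\{\vp<t\}\asymp s^r=t^{n/3}$.
\end{proof}

\section{Hyperk\"ahler metrics}\label{sec6}

\subsection{The main theorem}

\begin{thm}\label{main}
Let $(M,\Omega)$ be of elliptic type and of dimension $2r$. Then $M$ carries a complete hyperk\"ahler orbifold metric with holomorphic symplectic form $\Omega$. Its K\"ahler form has a global potential $\vp\geq0$ with $1+\vp\asymp\rho^{3/2}$, and large balls of radius $R$ about a fixed point have volume $\asymp R^{4r/3}$.
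\end{thm}

By Propositions~\ref{exist} and~\ref{compact}(b), some solution minimizes $\sup q$. In view of \S\ref{notation} and Lemma~\ref{balls}, the theorem follows from the next statement.

\begin{prop}\label{descent}
If $\vp$ is a solution with $\Lambda=\sup q>r$, then there is a solution with $\sup q<\Lambda$.
\end{prop}

The proof is given in \S\ref{proofdescent} after some preparation. We fix the solution $\vp$; all constants may now depend on it.

\subsection{Averages at infinity}\label{average}
We use the tensors $V$ and $S$ of \eqref{bochner}. We have
\[\nabla_jV^i=\delta_{ij},\qquad\nabla_{\bar j}V^i=\bar S_{ij},\qquad V\vp=\bar V\vp=P.\]
Put $\kappa=P/\vp$, a bounded function, and $e=\sqrt\vp\,|\nabla\Omega|$. We integrate $\Delta P=|S|^2+n$ and $\Delta(q-\Lambda)=|\nabla\Omega|^2$ against a cutoff function of $\vp/t$. By (L) and Lemma~\ref{balls} we obtain
\begin{equation}\label{l2}
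t^{-n/3}\int_{\vp<t}|S|^2\mu\lesssim1,\qquad t^{-n/3}\int_{\vp<t}t\,|\nabla\Omega|^2\mu\longrightarrow0.
\end{equation}

Let $\zeta_N(\vp)$ be a cutoff function equal to $1$ on $[2,N]$ and supported in $[1,2N]$, with $|\vp\zeta_N'|\lesssim1$. Define
\[\BE[f]=\frac1{\log N}\int f\,\zeta_N\,\vp^{-n/3}\mu .\]
Until \S\ref{proofdescent}, \emph{relations between such averages are understood up to terms that tend to zero as $N\to\infty$}. We have $\BE[1+|S|^2]\lesssim1$ and $\BE[e^2]=0$. So a term of size $O(e(1+|S|+e))$ has average zero. The terms involving $\zeta'_N$ below may also be dropped. We have two rules.

\smallskip

(R1) If $|f|\lesssim1+|S|$, then $\BE[Vf]=\BE[\bar Vf]=\frac n3\BE[(\kappa-3)f]$. Indeed, $\on{div}V=n$.

(R2) Let $\Xi$ be a tensor with $|\nabla\Xi|\lesssim|\nabla\Omega|$. Contract the action $[\nabla,\nabla]\Xi$ of the curvature on $\Xi$ with a tensor $\tau$ such that $|\tau|\lesssim\vp$ and $|\nabla\tau|\lesssim\sqrt\vp\,(1+|S|+e)$. The result has average zero, by one integration by parts.

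\subsection{Homogeneity}
The volume growth forces $\vp$ to be asymptotically homogeneous.

\begin{lem}\label{three}
We have $\BE[|\kappa-3|^2]=0$ and $\BE\big[|S(V,\cdot)-2\partial\vp|^2/\vp\big]=0$.
\end{lem}

\begin{proof}
Let $J$ be the unitary part of $\Omega^{-1}$, obtained by replacing every $\lambda_k$ with $1$. Then $|\nabla J|\lesssim|\nabla\Omega|$. The vector $Z=J(\partial\vp)$ is orthogonal to $V$ and has the same length. Put $a^{i\bar k}=V^i\bar V^k+Z^i\bar Z^k$. Up to terms containing $\nabla J$, we have $\on{div}Z=0$ and $\nabla_{\bar Z}Z=-V$. So by \eqref{bochner}, up to such terms,
\[\nabla_{\bar k}a^{i\bar k}=(n-2)V^i+P_{\bar i}.\]
Differentiating \eqref{bochner}, we get
\[a^{i\bar k}P_{i\bar k}=2P+|S(V,\cdot)|^2+|S(Z,\cdot)|^2\pm\big(\mathsf R(V,\bar V,V,\bar V)+\mathsf R(V,\bar V,Z,\bar Z)\big),\]
where $\mathsf R$ is the curvature tensor. The last bracket is a contraction of $\mathsf R(V,\bar V)\cdot J$, so (R2) applies to it.

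Let $f(\kappa)$ be nonnegative and nondecreasing, and let $F(\vp,P)=\vp^{-1-n/3}f(P/\vp)$. We multiply the last identity by $F\zeta_N$ and integrate by parts. Put $x=\on{Re}VP$. Since $Z\vp=0$ and $|S(V,\cdot)|^2=|\partial P|^2-2x+P$, the result is
\[\BE\Big[\vp^{n/3}\Big(F\big(2|\partial P|^2+(n-4)x+3P\big)+F_Px^2+F_\vp Px\Big)\Big]\leq0.\]
Substitute $P=\kappa\vp$ and $x=\vp(\kappa^2+y)$, where $y=\on{Re}V\kappa$. We obtain
\[\BE\Big[2f\vp|\partial\kappa|^2+f'y^2+(\kappa^2f+f_1)'\,y+f\kappa(\kappa-3)\big(\kappa-1-\tfrac n3\kappa\big)\Big]\leq0,\]
where $f_1(3)=0$ and $f_1'=\big((1-\frac n3)\kappa+n-4\big)f$. Applying (R1) to the third term gives
\begin{equation}\label{kappa}
\BE\Big[2f\vp|\partial\kappa|^2+(\kappa-3)\big(\kappa(\kappa-1)f+\tfrac n3f_1\big)\Big]\leq0.
\end{equation}

First take $f=(\kappa-3)_+^m$. Then $|f_1|\lesssim f/m$, so for large $m$ we get $\BE[(\kappa-3)_+^{m+1}]=0$. Also $\BE[\kappa-3]=0$, by (R1) for a constant function. This proves the first assertion. Next take $f=1$ in \eqref{kappa} to get $\BE[\vp|\partial\kappa|^2]=0$. The second assertion follows, because $S(V,\cdot)=(\kappa-1)\partial\vp+\vp\,\partial\kappa$.
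\end{proof}

\subsection{An approximate potential}
Let $B$ be the Hermitian endomorphism with $\langle B\xi,\xi\rangle=|\iota_\xi\Omega|^2$. Its eigenvalues are the $\lambda_k$, each taken twice. Let $A$ be its traceless part, and let $\alpha$ be the corresponding real $(1,1)$-form. We set
\[\beta=\partial\vp\circ A,\qquad g=\tfrac13\beta(V),\qquad\sigma(\xi,\xi')=S(A\xi,\xi')-S(\xi,A\xi').\]
The function $g$ is real. Up to $O(e)$ we have $-i\db\beta=\alpha$ and $\sigma_{ij}=\nabla_j\beta_i-\nabla_i\beta_j$.

\begin{lem}\label{exact}
We have $\BE[|\sigma|^2]=0$ and $\BE[|\partial g-\beta|^2/\vp]=0$.
\end{lem}

\begin{proof}
We have $\nabla_{\bar k}S_{ij}=\pm\mathsf R_{j\bar ki\bar l}\bar V^l$. The curvature tensor is symmetric in $i,j$. Hence $\nabla_{\bar k}\sigma_{ij}$ is a sum of contractions of $[\mathsf R,A]\otimes\bar V$ and of $\nabla A\otimes S$. By (R2), it does not contribute to the two averages below.

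Let $h=\sigma(AV,V)/\vp$. By (R1) and Lemma~\ref{three}, $\BE[\bar Vh]=0$. By the same lemma we may replace $\nabla_{\bar V}V$ by $2V$ and $\bar V\vp$ by $3\vp$. This gives $\BE[\bar Vh]=(4-3)\BE[h]$. So $\BE[h]=0$. Integrating by parts, we find
\[\BE\Big[\sum|\sigma_{ij}|^2\Big]=2\,\BE\big[\sigma_{ij}\nabla_{\bar j}\bar\beta_i\big]=\tfrac{2n}3\,\BE[h]=0.\]
Finally,
\[3\,\partial g=\beta+S(V,A\,\cdot)+\sigma(V,\cdot)+O(\sqrt\vp\,e),\]
and by Lemma~\ref{three} we may replace $S(V,A\,\cdot)$ by $2\beta$.
\end{proof}

\subsection{Proof of Proposition~\ref{descent}}\label{proofdescent}
We have $q(\omega+\eps\alpha)=q-\eps|A|^2+O(\eps^2)$. Since $\prod\lambda_k=1$, the norm $|A|$ is bounded below on the set where $q\geq(\Lambda+r)/2$. So there is $c>0$ such that for all small $\eps>0$, everywhere on $M$,
\begin{equation}\label{gain}
\log q(\omega+\eps\alpha)\leq\log\Lambda-c\eps.
\end{equation}
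We will approximate $\omega+\eps\alpha$ on a large set by a Ricci-flat metric.

Fix a large number $T$. By \eqref{l2} and Lemma~\ref{exact}, there are $t_j\to\infty$ with
\[t_j^{-n/3}\int_{\vp<3Tt_j}\big(t_j|\nabla A|^2+|\sigma|^2+|\partial g-\beta|^2/t_j\big)\mu\longrightarrow0.\]
We may assume that $Tt_j$ and $3Tt_j$ are regular values of $\vp$. We divide $\vp,\Omega,\alpha,\beta,g$ by $t_j$; this does not change $q$. We divide all integrals by the volume of the new set $\{\vp<1\}$. Below, the constants $C$ and those in $\lesssim$ do not depend on $T,\eps,j$. The symbol $O$ may depend on $T$, and $o(1)$ tends to zero as $j\to\infty$ with $T,\eps$ fixed. We take $\eps$ small in terms of $T$.

For Hermitian metrics $\omega',\omega''$ put
\[\CalD(\omega'|\omega'')=\on{tr}_{\omega''}\omega'-n-\log(\omega'^n/\omega''^n)\geq0,\]
and let $\delta(\omega',\omega'')$ be their pointwise distance in the symmetric space $\on{GL}(n)/\on U(n)$. Then $\min(\delta,\delta^2)\lesssim\CalD$, and $\log q$ is Lipschitz with respect to $\delta$.

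\subsubsection{A Dirichlet problem}
Let $\chi$ be a cutoff function of $\vp/T$, equal to $1$ for $\vp\leq T$ and to $0$ for $\vp\geq2T$. Set
\[\alpha'=\chi\alpha+i\beta\wedge\db\chi+i\partial\chi\wedge\bar\beta+g\,dd^c\chi,\qquad f=\on{tr}_\omega\alpha'.\]
Then $|\alpha'|\lesssim1$, and on $\{\vp\leq T\}$ we have $\alpha'=\alpha$ and $f=0$. By the choice of $t_j$, both $d\alpha'$ and $\alpha'+i\db(\chi\beta+g\,\partial\chi)$ are $o(1)$ in $L^2$.

By (D) we solve $\omega_\psi^n=(1+\eps f)\omega^n$ on $\{\vp<3T\}$, where $\omega_\psi=dd^c\psi$ and $\psi=3T$ on the boundary. The barriers $3T+(1\pm C\eps)(\vp-3T)$ show that $v=(\psi-\vp)/\eps$ satisfies $|v|\leq CT$. On the boundary $d\psi=\lambda\,d\vp$ with $\lambda>0$. By Stokes' theorem,
\[\int\eps\Delta v\,\omega^n=\int_{\vp=3T}n(\lambda-1)\,d^c\vp\wedge\omega^{n-1}\leq\int_{\vp=3T}(\lambda^n-1)\,d^c\vp\wedge\omega^{n-1}=\int\eps f\omega^n.\]
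Since $\CalD(\omega_\psi|\omega)=\eps\Delta v-\log(1+\eps f)$, we get
\begin{equation}\label{second}
\int\CalD(\omega_\psi|\omega)\leq\frac{\eps^2}2\int f^2+O(\eps^3).
\end{equation}
In particular $\|\Delta v-f\|_{L^1}=O(\eps)$ and $\|dd^cv\|_{L^1}=O(1)$. Also $\|\partial v\|_{L^2}=O(1)$, by integration by parts.

Another integration by parts shows that the integrals of $\alpha'\wedge\alpha'\wedge\omega^{n-2}$ and of $dd^cv\wedge\alpha'\wedge\omega^{n-2}$ are $o(1)$. That is,
\[\int|\alpha'|^2=\int f^2+o(1),\qquad\int\langle dd^cv,\alpha'\rangle=\int f^2+O(\eps)+o(1).\]
Taylor expansion in $\eps\alpha'$ gives
\[\CalD(\omega_\psi|\omega+\eps\alpha')=\CalD(\omega_\psi|\omega)-\eps^2\langle dd^cv,\alpha'\rangle+\tfrac{\eps^2}2|\alpha'|^2+O\big(\eps^3(1+|dd^cv|)\big).\]
By \eqref{second}, the integral of the right side is at most $O(\eps^3)+o(1)$. Hence
\begin{equation}\label{close1}
\int\delta(\omega_\psi,\omega+\eps\alpha')=O(\eps^{3/2})+o(1).
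\end{equation}

\subsubsection{Restoring the gradient bound}
The metric $\omega_\psi$ is Ricci-flat on $\{\vp<T\}$, but we have no bound on its $P$. We correct this in two steps.

First we solve $\omega_1^n=e^{\vp_1-\psi}\omega^n$ on $\{\vp<T\}$, where $\omega_1=dd^c\vp_1$, with boundary value $T-C\eps T$. The function $\vp-C\eps T\leq\psi$ is a subsolution, so $\vp_1\geq\vp-C\eps T\geq-1$. By the maximum principle, $w=\vp_1-\psi$ satisfies $-2C\eps T\leq w\leq0$. Lemma~\ref{grad}(b) gives $P_1\lesssim T$ on the boundary. Also $\on{Ric}\omega_1=\omega_\psi-\omega_1\geq-\omega_1$. So for large $T$, Lemma~\ref{grad}(a) gives
\[P_1\leq(6n+1+\vp_1)^2.\]
It follows that $b=(6n+1+\vp_1)^{3/2}$ satisfies $\Delta_1b\leq b$. On the other hand, $\Delta_1w\leq n-ne^{-w/n}\leq w$. By the maximum principle, $-w\lesssim\eps T^{-1/2}b$. Thus
\[-\theta\eps\leq w\leq0\ \text{ on }\{\vp_1\leq5\},\qquad\text{where }\theta=CT^{-1/2}.\]

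Next we choose a regular value $a\in(4,5)$ of $\vp_1$. We solve $\omega_2^n=\omega^n$ on $\{\vp_1<a\}$, where $\omega_2=dd^c\vp_2$, with boundary value $a$. Then $a+(1+\theta\eps)(\vp_1-a)\leq\vp_2\leq\vp_1$. By Lemma~\ref{grad}(b), $P_2\lesssim1$ on the boundary. With Lemma~\ref{grad}(a) we conclude that
\begin{equation}\label{phi2}
|\vp_2-\psi|\lesssim\theta\eps,\qquad P_2\lesssim\vp_2-\min\vp_2.
\end{equation}

\subsubsection{Comparison of the two Ricci-flat metrics}
Put $y=\psi-\vp_2$, and
\[Q=\sum_{k=0}^{n-1}\omega_\psi^k\wedge\omega_2^{n-1-k},\qquad Q'=\sum_{k=0}^{n-2}(n-1-k)\,\omega_\psi^k\wedge\omega_2^{n-2-k}.\]
Since $\omega_\psi^n=\omega_2^n$, we have $dd^cy\wedge Q=0$ and $\CalD(\omega_\psi|\omega_2)\,\omega^n=-(dd^cy)^2\wedge Q'$. We integrate the second identity against a cutoff function of $\vp_2$, and the first against $y$ times the square of another one. By \eqref{phi2}, the gradients and complex Hessians of these cutoffs are bounded with respect to $\omega_2$. We obtain
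\[\int_{\vp_2<3}\CalD(\omega_\psi|\omega_2)\lesssim\int_{\vp_2<10/3}i\partial y\wedge\db y\wedge Q\lesssim(\theta\eps)^2\int_{\vp_2<11/3}\omega_2\wedge Q\lesssim(\theta\eps)^2,\]
where the last step is \eqref{cln}. Together with \eqref{close1}, this gives
\[\int_{\vp_2<3}\delta(\omega_2,\omega+\eps\alpha)\leq C\theta\eps+O(\eps^{3/2})+o(1).\]

\subsubsection{End of the proof}
As $\omega_2$ is Ricci-flat, $\log q(\omega_2)$ is subharmonic. By \eqref{gain}, the subharmonic function $(\log q(\omega_2)-\log\Lambda+c\eps)_+$ is $\lesssim\delta(\omega_2,\omega+\eps\alpha)$. By \eqref{phi2}, Corollary~\ref{mv}(b) applies to the potential $\widetilde\vp_j=t_j(\vp_2-\min\vp_2)$ at $t=t_j$, with a constant independent of $T,\eps,j$. So on $\{\widetilde\vp_j\leq t_j\}$ we have
\[\log q(\omega_2)\leq\log\Lambda-c\eps+CT^{-1/2}\eps+O(\eps^{3/2})+o(1).\]
We choose $T$ large, then $\eps$ small. For all large $j$ the right side is at most $\log\Lambda-c\eps/2$.

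The function $\widetilde\vp_j$ differs from the original solution by at most $C\eps Tt_j$, and $(dd^c\widetilde\vp_j)^n=\mu$. Hence it restricts to a $(C',c't_j)$-potential, with $C',c'>0$ independent of $j$. By Proposition~\ref{compact}(a), a subsequence converges to a solution with $q\leq\Lambda e^{-c\eps/2}$.

This completes the proofs of Proposition~\ref{descent} and Theorem~\ref{main}. \hfill$\Box$

\section{Feigin--Odesskii moduli spaces}\label{sec7}

\subsection{A criterion}
Let $\mathcal S$ be a torsor under $(\BC^\times)^r$ over an $r$-dimensional abelian variety $\mathcal A$. We assume that it has a symplectic form locally equal to $\sum dw_k\wedge d\log y_k$, where $w_k$ are coordinates on $\mathcal A$ and $y_k$ are coordinates on the fibers. Let a finite group $\Gamma$ act symplectically on $\mathcal S$, covering a faithful action on $\mathcal A$. This is the generic structure of a reduced elliptic Coulomb branch.

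\begin{lem}\label{criterion}
Let $(M,\Omega)$ be an irreducible affine symplectic variety with quotient singularities. Suppose that an open subset of $M$ has a surjective morphism to $\mathcal A/\Gamma$, and is symplectomorphic to $\mathcal S/\Gamma$ over a dense open subset of $\mathcal A/\Gamma$. Then $(M,\Omega)$ is of elliptic type.
\end{lem}

\begin{proof}
Condition (a) of Definition~\ref{ell} holds on the $(\BP^1)^r$-bundle compactifying $\mathcal S$. In its valuative form it descends along generically finite maps. The regular functions on $M$ are Laurent polynomials in $y$, so the set $\{\log|p|<s\}$ has volume $\gtrsim s^r$. This forces (b).

Let $f$ be as in (c). Then $f\cdot(\Omega^r)^{\otimes m}$ is logarithmic along every divisorial valuation, and so $f$ is constant on a general torus fiber. Thus $f$ comes from a rational function on $\mathcal A/\Gamma$. By surjectivity this function has no poles. Hence it is constant.
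\end{proof}

\subsection{Elliptic zastava}
We follow the notation of~\cite{fmp}. Let $G$ be simply laced, and let $T\subset B$ be a maximal torus and a Borel subgroup. Let $\CK_T$ and $\CL_T$ be $T$-bundles on $E$ of degrees $0$ and $-\alpha$, and let $\CF_G=\on{Ind}_T^G\CK_T$. The Feigin--Odesskii stack $M(\CF_G,\CL_T)$ is the fiber of $\on{Bun}_B\to\on{Bun}_G\times\on{Bun}_T$ over the stacky point $[\CF_G]\times[\CL_T]$. It is the truncation of a $0$-shifted symplectic stack~\cite[\S6.1]{fmp}. For general $\CK_T$ it contains the reduced elliptic zastava as an open substack~\cite[\S6.3]{fmp}. We write $|\alpha|$ for the sum of the coefficients of $\alpha$ in the basis of simple coroots.

\begin{thm}\label{zastava}
Let $\alpha$ be dominant with $r=|\alpha|-\on{rk}G>0$, and let $\CK_T,\CL_T$ be general. Let $M$ be the coarse space of the connected component of $M(\CF_G,\CL_T)$ containing the reduced elliptic zastava. Then $M$ is an affine variety of elliptic type and of dimension $2r$. In particular, it has a complete hyperk\"ahler metric whose holomorphic symplectic form is the Feigin--Odesskii form.
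\end{thm}

\begin{proof}
Since $\alpha$ is dominant and $\CL_T$ is general, the line bundles associated to $\CL_T$ and the positive roots have no sections. So the $B$-bundles with an identification of the induced $T$-bundle with $\CL_T$ form an affine space $\BA$, see~\cite[Appendix]{fm}. Thus $M(\CF_G,\CL_T)=[Z/T]$ for a locally closed subscheme $Z\subset\BA$.

Choose a line bundle $\mathcal N$ of degree zero with $H^\bullet(E,\on{ad}\CF_G\otimes\mathcal N)=0$. The same vanishing for the induced $G$-bundle defines an open subset $\BA'\subset\BA$ containing $Z$. It is the nonvanishing locus of a section of a determinant line bundle, so it is affine. It consists of semistable $G$-bundles. Since $\CK_T$ is general, every semistable bundle that is $S$-equivalent to $\CF_G$ is isomorphic to it. So $Z$ is set-theoretically a fiber of the map from $\BA'$ to the coarse moduli space of semistable bundles. Hence $Z$ is affine.

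Suppose that a point of $Z$ has an infinite stabilizer. Then its $B$-structure is preserved by a nontrivial one-parameter subgroup of $\on{Aut}\CF_G=T$. So it comes from a reduction to a Borel subgroup of a proper Levi subgroup. A nontrivial character $\chi$ of this Levi subgroup gives an isomorphism $\CL^{w\chi}\simeq\CK^\chi$ for some element $w$ of the Weyl group. This does not happen for general $\CL_T$.

Thus all stabilizers are finite. The tangent complex is self-dual, so it is concentrated in degree zero, and $[Z/T]$ is a smooth symplectic Deligne--Mumford stack. Hence $M$ is an irreducible affine symplectic variety with quotient singularities.

By~\cite[\S\S5.2, 6.4]{fmp}, the reduced zastava with its Feigin--Odesskii form is symplectomorphic to a reduced Coulomb zastava. Write $\alpha=\sum a_i\alpha_i$. The factorization morphism maps the latter space onto $\prod_i\BP^{a_i-1}=\mathcal A/\Gamma$, where $\mathcal A\subset\prod_iE^{a_i}$ is a fiber of the summation maps and $\Gamma=\prod_iS_{a_i}$. Away from the diagonals it is $\mathcal S/\Gamma$, where $\mathcal S$ is the Hamiltonian reduction of a product of $\BC^\times$-torsors over $E$, each with the form $dw\wedge d\log y$~\cite[\S5.1]{fmp}. So Lemma~\ref{criterion} and Theorem~\ref{main} apply.
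\end{proof}

\begin{rem}
The assumption that $G$ is simply laced enters only through the formula for the symplectic form in~\cite{fmp}. Kalmykov~\cite{ka} has computed this form for the other types.
\end{rem}

\end{document}
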